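\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Fb}{\breve{F}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Small points in iterated extensions}
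\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map over a number field $K$, and let $K_\infty$ be the field generated by one backward orbit $(a_n)$ of $f$. The $a_n$ have canonical height tending to zero, and the dynamical analogue of R\'emond's conjecture predicts that they account for all the small points of $K_\infty$. We prove this for every map with purely inseparable good reduction at some place, apart from power, Chebyshev and Latt\`es maps. Under a ramification hypothesis, we also prove it for postcritically infinite polynomials of any degree with inseparable good reduction. The result applies to the canonical height of every rational map, and to all points of bounded degree over $K_\infty$. It follows that $K_\infty$ has the Bogomolov property for the Weil height and for every abelian variety, and that the dynamical Lehmer conjecture holds on $K_\infty$.
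\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $f\in K(X)$ be a rational map of degree $d\ge 2$, and let $\hh_f$ be its canonical height. A \emph{backward orbit} of $f$ is a sequence $(a_n)_{n\ge0}$ in $\PP^1(\Qbar)$ with $a_0\in\PP^1(K)$ and $f(a_{n+1})=a_n$. It generates the \emph{iterated extension}
\[
K_\infty:=\bigcup_n K_n,\qquad K_n:=K(a_n).
\]
Since $\hh_f(a_n)=d^{-n}\hh_f(a_0)$, this field contains points of arbitrarily small height, and one would like to know whether it contains any others. The small points of an infinite extension have been studied most successfully in three situations:
\begin{enumerate}
\item If the local degrees at some prime are bounded, then the field has the \emph{Bogomolov property}: its nonzero heights are bounded away from zero. This is due to Bombieri and Zannier \cite{BZ} for the Weil height, and to Baker and Hsia \cite{BH} for canonical heights of polynomials.
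\item Abelian extensions have the Bogomolov property, by work of Amoroso, Dvornicich and Zannier \cite{AD}, \cite{AZ}. Habegger \cite{Ha} extended this to torsion fields of elliptic curves over $\Q$. Ferraguti and Pagano \cite{FP} recently treated canonical heights over abelian extensions; see also \cite{JSX}.
\item R\'emond \cite{Re} conjectured that in a field generated by the division group of a finitely generated subgroup of $\Qbar^\times$, the only small points are the division points themselves. For roots of prime power order, see Amoroso \cite{Am} and Conti, Del Corso, Plessis and Terracini \cite{CDPT}.
\end{enumerate}

The third item contains the case $f=X^d$ of our question, and the work on it relies on the group law. For other maps there is no group law, $K_\infty/K$ is in general not Galois, and we know of no earlier description of its small points. The best available bound appears to be Mello's \cite{Me}. For polynomials lifting Frobenius at some place it gives $\hh_f(\alpha)\ge [K(\alpha):K]^{-1-o(1)}$ for all non-preperiodic $\alpha\in\Qbar$. This falls just short of the dynamical Lehmer conjecture \cite[Conjecture~3.25]{Si}, and gives no gap independent of the degree.

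In this paper we answer the question for the following class of orbits. Call $f$ \emph{special} if it is conjugate to $X^{\pm d}$, to $\pm T_d$ with $T_d$ the Chebyshev polynomial, or to a Latt\`es map.

\begin{definition}\label{def:adm}
Let $v$ be a finite place of $K$ at which $f$ has good reduction, and suppose that the reduced map $\bar f$ is inseparable. The backward orbit $(a_n)$ is \emph{admissible at $v$} in either of the following cases.
\begin{enumerate}
\item[(A)] The map $\bar f$ is purely inseparable, $f$ is not special, and the $a_n$ are not all periodic.
\item[(B)] The map $f$ is not postcritically finite, it is either a polynomial or indecomposable over $\Qbar$, and the ramification indices above $v$ in the extensions $K_n/K$ are unbounded.\footnote{By Lemma~\ref{lem:outer}, the last condition holds if $[K_{n+1}:K_n]=d$ for all large $n$. The eventual stability conjecture of Jones and Levy \cite{JL} predicts that this is so unless all the $a_n$ are periodic.}
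\end{enumerate}
\end{definition}

Our main result is a relative one. It says that the orbit contributes only the expected small points, even over a very large base field.

\begin{theorem}\label{MT}
Let $(a_n)$ be admissible at $v$, let $E/K$ be any algebraic extension unramified above $v$, and put $E_\infty:=EK_\infty$. Let $e\ge1$.
\begin{enumerate}
\item\label{MT1} Let $g\in K(X)$ have degree at least $2$. There exist $\varepsilon>0$, an integer $D$, and a finite set $\mathcal C$ of irreducible curves in $\PP^1\times\PP^1$ such that every $\alpha\in\PP^1(\Qbar)$ with
\[
[E_\infty(\alpha):E_\infty]\le e\qquad\text{and}\qquad \hh_g(\alpha)<\varepsilon
\]
satisfies either $[E(\alpha):E]\le D$, or $(a_n,\alpha)\in C$ for some $n$ and some $C\in\mathcal C$. Each $C\in\mathcal C$ dominates both factors and is preperiodic under $(f^a,g^b)$, for some $a,b\ge1$ with $\deg f^a=\deg g^b$.
\item\label{MT2} Let $A/K$ be an abelian variety, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. There exist $\varepsilon>0$ and $D$ such that every $\alpha\in A(\Qbar)$ with $[E_\infty(\alpha):E_\infty]\le e$ and $\hh(\alpha)<\varepsilon$ satisfies $[E(\alpha):E]\le D$.
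\end{enumerate}
\end{theorem}

Taking $E=K$, we deduce:

\begin{corollary}\label{MC}
Let $(a_n)$ be admissible at some place and let $e\ge 1$. Among the points of degree at most $e$ over $K_\infty$, the following hold.
\begin{enumerate}
\item\label{MC1} For some $\varepsilon>0$, only finitely many have Weil height less than $\varepsilon$.
\item\label{MC2} The same is true for the N\'eron--Tate height on any abelian variety $A/K$. In particular $A(K_\infty)_{\mathrm{tors}}$ is finite.
\item\label{MC3} For each $g\in K(X)$ of degree at least $2$ there is $c>0$ such that $\hh_g(\alpha)\ge c/[K(\alpha):K]$ whenever $\alpha$ is not preperiodic for $g$.
\item\label{MC4} If $a_0$ is not preperiodic for $f$, then each such $g$ has only finitely many preperiodic points.
\end{enumerate}
\end{corollary}

\begin{example}\label{ex:nested}
Let $d,c\ge2$ be integers with $(d,c)\ne(2,2)$. Then Corollary~\ref{MC} applies to the field of nested radicals
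\[
\Q\Bigl(\sqrt[d]{c},\ \sqrt[d]{c+\sqrt[d]{c}},\ \dots\Bigr),
\]
for any choice of the roots. Indeed, this is an iterated extension for the postcritically infinite polynomial $X^d-c$ and $a_0=0$. Valuations at a prime dividing $c$ show that $[K_n:\Q]/d^n$ is bounded below, so $[K_{n+1}:K_n]=d$ for large $n$. Hence (B) holds at any prime dividing $d$.
\end{example}

As in \cite{AD}, we compare a small point of $K_n$ with its conjugates over $K_{n-1}$ at a ramified place. Wild ramification forces the conjugates of any element of $K_n$ to be a bounded $v$-adic analytic function of the conjugates of $a_n$ (\S\ref{sec:ram}). Suppose that the element is small and algebraically unrelated to $a_n$. Equidistribution then shows that the function remains analytic when the conjugates of $a_n$ are permuted by the \emph{geometric} monodromy of the iterates of $f$ (\S\ref{sec:descent}). There is enough monodromy to force such a function to be nearly constant (\S\ref{sec:mon} and \S\ref{sec:interp}), and so the element lies in $K_{n-1}$. Algebraic relations with $a_n$ are controlled in \S\ref{sec:proofs} by the dynamical Bogomolov theorems of Ghioca, Nguyen and Ye \cite{GNY1}, \cite{GNY2}.

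\begin{notation}\label{not}
We put $F:=K_v\subset\C_p$ and fix a uniformizer $\varpi$ of $F$. We write $F^{\mathrm{ur}}$ for the maximal unramified extension of $F$ and $\Fb$ for its completion. The absolute value and valuation are normalized by $|p|=1/p$ and $\val(p)=1$. For a polynomial $Q$, we write $\|Q\|$ for the largest absolute value of a coefficient. A \emph{$v$-embedding} is an embedding $\Qbar\to\C_p$ extending $K\subset F$. We put $E_n:=E(a_n)$, and write $h$ for the Weil height.

In proving Theorem~\ref{MT} we may enlarge $K$ by a finite extension (enlarging $E$ accordingly, and choosing a place above $v$ at which the orbit is still admissible), discard finitely many $a_n$, and conjugate $f$. As $\bar f'=0$, the fixed points of every $\bar f^n$ are simple, so $\bar f$ has infinitely many cycles. We move a point of a cycle not containing $\bar a_0$ to $\infty$. Thus we assume throughout that \emph{all iterated preimages of $a_0$ in $\PP^1(\C_p)$ lie in $\OO_{\C_p}$}. The points of an admissible orbit are not all periodic, so we may also assume that they are pairwise distinct.
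\end{notation}

\section{Ramification in a backward orbit}\label{sec:ram}

In this section $f$ has inseparable good reduction at $v$. We show that $a_n$ generates the local ring of integers up to a conductor which is independent of $n$. Ramification in such towers was studied by Cais and Davis \cite[\S7]{CD} when the $a_n$ are uniformizers. For monic polynomials, Barcau and Pa\c sol \cite{BP} proved that a ramified tower has unbounded different. We need a sharper statement, and give a complete proof.

A \emph{node} is a point $\iota(a_n)$, with $\iota$ a $v$-embedding. Its \emph{children} are the points $\iota'(a_{n+1})$ with $\iota'(a_n)=\iota(a_n)$. For a node $y$, let $\omega(y)$ be the Teichm\"uller lift of its residue and put $z(y):=y-\omega(y)$. We call $y$ \emph{outer} if $|z(y)|>|\varpi|$. If $y'$ is a child of $y$, then
\begin{equation}\label{eq:series}
z(y)=\sum_{i\ge0}c_i\,z(y')^i,\qquad c_i\in\OO_{\Fb},\quad c_0,\dots,c_{m-1}\in(\varpi),\quad |c_m|=1.
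\end{equation}
Here the series is the expansion of $f(\omega(y')+X)-\omega(y)$, and $m$ is the local degree of $\bar f$ at the residue of $y'$. In particular $p\mid m$.

\begin{lemma}\label{lem:outer}
An outer node exists if and only if the ramification indices above $v$ in $K_n/K$ are unbounded. This is so in case \textup{(A)}, and also whenever $[K_{n+1}:K_n]=d$ for all large $n$.
\end{lemma}

\begin{proof}
If $y$ is outer, then \eqref{eq:series} gives $|z(y')|^m=|z(y)|$. So all descendants of $y$ are outer, and the ramification indices are unbounded.

Suppose that no node is outer. The series \eqref{eq:series} contracts distances in the disc $|X|\le|\varpi|$ by a factor $|\varpi|$. Hence two backward orbits of nodes with the same residues coincide. Comparing $(\iota a_n)$ with its image under an element of inertia, we see that every $K_n/K$ is unramified above $v$.

In case (A), the map $\bar f$ is bijective and permutes the rational points over the residue field of $F$. So the residues of $\iota(a_n)$ are periodic in $n$, say with period $N$. Then $a_n=a_{n+N}$ for all $n$, which is excluded.

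Finally, if $[K_{n+1}:K_n]=d$ for all $n\ge n_0$, then all iterated preimages of $\iota(a_{n_0})$ are nodes. Two of the $d$ distinct preimages of $\iota(a_{n_0})$ have the same residue, since $\bar f$ is inseparable. As $f$ maps residue discs onto residue discs, they extend to distinct backward orbits with the same residues. This is again a contradiction.
\end{proof}

Assume now that there is an outer node. For an outer node $y$, let $r(y)\ge1$ be the order of $z(y)$ in the discretely valued field $\Fb(y)$. By \eqref{eq:series} and Weierstrass preparation, a child $y'$ satisfies
\[
[\Fb(y'):\Fb(y)]\le m,\qquad r(y')=r(y)\,[\Fb(y'):\Fb(y)]/m.
\]
Fix an outer node $y_0$ for which $r:=r(y_0)$ is minimal. Then at every step among its descendants the degree equals $m$, and every descendant $y$ has $r(y)=r$. Applying Weierstrass preparation to $f^n$, we obtain:
\begin{equation}\label{eq:stable}
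\parbox{0.85\textwidth}{If $y$ is $y_0$ or a descendant of it, and $y'$ is an $n$-th descendant of $y$, then the conjugates of $y'$ over $\Fb(y)$ are exactly the roots of $f^n(X)=y$ in the residue disc of $y'$. The derivative at $y'$ of the minimal polynomial of $y'$ is $(f^n)'(y')$ times a unit.}
\end{equation}

Put $M_0:=\Fb(y_0)$. For a finite extension $M/M_0$ write $\Omega_M:=\Omega_{\OO_M/\OO_{M_0}}$. This module is generated by the differential of a uniformizer, and its annihilator is the different \cite[III, \S7]{Se}, whose valuation we denote by $\mathfrak d(M)$. For $M\subset M'$ the map $\OO_{M'}\otimes\Omega_M\to\Omega_{M'}$ is injective, by transitivity of the different and a count of lengths.

\begin{lemma}\label{lem:dy}
Let $y_0,y_1,\dots$ be nodes, each a child of the one before, and put $M_n:=\Fb(y_n)$. Then $dy_n\ne0$ in $\Omega_{M_n}$ for all large $n$.
\end{lemma}

\begin{proof}
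Let $\pi$ be a uniformizer of $M_n$. Write $z:=z(y_n)=H(\pi)$, where $H=\sum_{i\ge r}\eta_iX^i$ has Teichm\"uller coefficients and $\eta_r\neq0$. Then $dy_n=H'(\pi)\,d\pi$. It suffices to show that $\val H'(\pi)$ is bounded for large $n$, and that $\mathfrak d(M_n)\to\infty$.

The absolute ramification index $e_n$ of $M_n$ is divisible by $p^n$, so we may assume $\val(e_n)>\val(r)$. A nonzero term $i\eta_i\pi^{i-1}$ of $H'(\pi)$ has valuation $\val(i)+(i-1)/e_n$. If $i$ minimizes this, then $\val(i)\le\val(r)$. Two minimizing indices are congruent modulo $e_n$, so they have the same valuation, and so they are equal. Thus $\val H'(\pi)\le\val(r)+r$.

Next, the numbers $\val f'(y_i)$ for $i\ge1$ are at least $\val(\varpi)$, and are finite by \eqref{eq:stable}. They are bounded above by a constant $B$. Indeed, if $c$ is a zero of the numerator of $f'$, then $\omega(y_i)-c$ lies in the discretely valued field $\Fb(c)$, while $\val z(y_i)$ is positive and tends to $0$. So $\val(y_i-c)\le\val z(y_i)$ for large $i$.

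Let $\sigma$ range over the nontrivial $M_0$-embeddings of $M_n$ in $\C_p$. If $i$ is least with $\sigma y_i\ne y_i$, then
\[
\val(\sigma z-z)\le\val(\sigma y_i-y_i)\le\val f'(y_i)\le B
\]
by \eqref{eq:series} and \eqref{eq:stable}. Write $H(X)-z$ as a unit times $\prod_{l=1}^r(X-\xi_l)$, so that $\val(\sigma z-z)=\sum_l\val(\sigma\pi-\xi_l)$. For each $l$ choose $\sigma_l$ maximizing $\val(\sigma\pi-\xi_l)$. Then
\[
\sum_{\sigma}\val(\sigma\pi-\xi_l)\le B+\sum_{\sigma\ne\sigma_l}\val(\sigma\pi-\sigma_l\pi)\le B+\mathfrak d(M_n).
\]
Summing over $l$ and using \eqref{eq:stable} gives
\[
n\val(\varpi)\le\val\,(f^n)'(y_n)\le r\bigl(B+\mathfrak d(M_n)\bigr).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Let $(a_n)$ be admissible at $v$. After replacing $K$ by some $K_{n_0}$, $v$ by a suitable place above it, and $a_n$ by $a_{n+n_0}$, there is a constant $\Lambda\ge1$ such that every node $y=\iota(a_n)$ has the following properties.
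\begin{enumerate}
\item\label{loc1} Every root of $f^n(X)=a_0$ in the residue disc of $y$ is conjugate to $y$ over $F^{\mathrm{ur}}$.
\item\label{loc2} Every $\beta\in\Fb(y)$ equals $Q(y)$ for some $Q\in\Fb[X]$ with $\|Q\|\le\Lambda|\beta|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dy}, some descendant $y_*=\iota(a_{n_0})$ of $y_0$ has $dy_*\ne0$. We pass to $K_{n_0}$ with the place induced by $\iota$. The new field $\Fb$ is $M_*:=M_0(y_*)$, and the new nodes are $y_*$ and its descendants. So the orbit remains admissible, and (\ref{loc1}) follows from \eqref{eq:stable}.

Let $y$ be an $n$-th descendant of $y_*$ and put $M:=M_*(y)$. In $\Omega_M$ we have $(f^n)'(y)\,dy=dy_*\ne0$, and so $\val\,(f^n)'(y)<\mathfrak d(M)$. By \eqref{eq:stable} and \cite[III, \S6]{Se}, the conductor of $\OO_{M_*}[y]$ in $\OO_M$ has valuation
\[
\val\,(f^n)'(y)-\bigl(\mathfrak d(M)-\mathfrak d(M_*)\bigr)<\mathfrak d(M_*).
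\]
This bound does not depend on $y$. Multiplying a nonzero $\beta$ by a power of $p$ so that $1/p<|\beta|\le1$, we obtain (\ref{loc2}).
\end{proof}

We make this replacement once and for all.

\section{Monodromy of the iterates}\label{sec:mon}

This section is purely geometric. We produce a large supply of monodromy elements with many fixed points.

Let $x$ be an indeterminate, fix an algebraic closure $\mathcal K$ of $\Qbar(x)$, and put
\[
t_k:=f^k(x),\qquad X_k:=\{x'\in\mathcal K: f^k(x')=t_k\},\qquad \Gamma_k:=\Gal(\mathcal K/\Qbar(t_k)).
\]
Thus $\{x\}=X_0\subset X_1\subset\cdots$ and $\Gamma_0\subset\Gamma_1\subset\cdots$, and $\Gamma_j$ preserves $X_k$ for all $k\ge j$. Put $X_\infty:=\bigcup X_k$, and let $G_k$ be the transitive permutation group of $X_k$ induced by $\Gamma_k$. For $s\in X_\infty$ let $i(s)$ be the least $i\ge1$ with $s\in X_i$. The \emph{weight} of a subset $S\subset X_\infty$ is
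\[
\wt(S):=\sum_{s\in S}d^{-i(s)}.
\]
Note that $\wt(X_j)\ge j/2$. We call $\gamma\in\Gamma_j$ \emph{finitary} if it moves only finitely many points of $X_\infty$, and \emph{mild} if its fixed points in $X_\infty$ have infinite weight. Finitary elements are mild, and both notions are stable under conjugation in $\Gamma_j$.

Let $P\subset\PP^1(\Qbar)$ be the set of critical values of the iterates of $f$, and let $P_0$ be the finite set of preperiodic points in $P$. A point which is not preperiodic is \emph{wandering}. Write $m_l(w)$ for the local degree of $f^l$ at $w$.

\begin{lemma}\label{lem:inertia}
Let $\tau\in\Gamma_j$ topologically generate the inertia group of a place of $\mathcal K$ above $t_j=u$.
\begin{enumerate}
\item If $u$ is wandering, then $\tau$ is finitary.
\item If $u\in P_0$, and $f^l(w)=u$ with $w\notin P$, then $\tau^{m_l(w)}$ is mild.
\end{enumerate}
\end{lemma}

\begin{proof}
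For $k\ge j$, the element $t_k$ specializes at the given place to $u_k:=f^{k-j}(u)$, and $X_k$ specializes onto $f^{-k}(u_k)$. Let $x'\in X_k$ specialize to $u'$. Comparing Puiseux expansions in a local parameter at $t_k=u_k$, we see that
\begin{equation}\label{eq:fix}
\tau^m\text{ fixes }x'\iff m_k(u')\text{ divides }m\cdot m_{k-j}(u).
\end{equation}

(1) For large $k$, the point $u_{k+1}$ is not a critical value of $f$. Moreover $u_k$ is its only possible preimage in $P$, because each of the finitely many critical orbits enters the orbit of $u$ at most once. So if $x'\in X_{k+1}\setminus X_k$, then $f^k(x')$ specializes to a noncritical point outside $P$. Hence $m_{k+1}(u')=1$, and $\tau$ fixes $x'$.

(2) Choose $i$ such that $f^i(u)$ is periodic, and put $L:=l+i$. For infinitely many $k\ge j$ we have $u_{k+L}=f^i(u)=f^L(w)$. For such $k$, at least $d^k$ points of $X_{k+L}$ specialize to a point $u'\in f^{-k}(w)$. None of them lies in $X_k$, since $u_k\in P$ and $w\notin P$. As $m_{k+L}(u')=m_l(w)\,m_i(u)$, they are all fixed by $\tau^{m_l(w)}$, by \eqref{eq:fix}. So the fixed points in $X_{k+L}\setminus X_k$ have weight at least $d^{-L}$, for infinitely many $k$.
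\end{proof}

For $u\in P_0$, let $\rho(u)$ be the greatest common divisor of the integers $m_l(w)$ with $f^l(w)=u$ and $w\notin P$. If there are none, put $\rho(u):=\infty$.

\begin{lemma}\label{lem:chi}
If $f$ is not special, then $\chi:=2-\sum_{u\in P_0}\bigl(1-1/\rho(u)\bigr)$ is positive.
\end{lemma}

\begin{proof}
For any $u$, the sequence $d^{-l}\#f^{-l}(u)$ is nonincreasing. Its limit $\theta(u)$ is less than $1$ if $u\in P$. The Riemann--Hurwitz formula gives $\sum_u(1-\theta(u))\le2$. For $u\in P_0$ we have $\#f^{-l}(u)\le\#P_0+d^l/\rho(u)$, and so $\theta(u)\le1/\rho(u)$. This inequality is strict if some $w\notin P$ with $f^l(w)=u$ has $m_l(w)>\rho(u)$, since then
\[
\#f^{-l-k}(u)\le\#P_0+d^k+\bigl(d^{l+k}-m_l(w)d^k\bigr)/\rho(u).
\]

Suppose that $\chi\le0$. Then $\theta=1$ outside $P_0$ and $\theta=1/\rho$ on $P_0$. Hence $P=P_0$, and setting $\rho:=1$ outside $P$ we have $m_l(w)=\rho(f^l(w))$ for all $w\notin P$ and $l\ge0$. Every point $z$ with infinitely many iterated preimages is of the form $f^l(w)$ with $w\notin P$. It therefore satisfies $\rho(f(z))=m_1(z)\rho(z)$. The existence of such a function $\rho$ characterizes the special maps \cite[Theorem~4.1]{Mi}.
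\end{proof}

\begin{proposition}\label{prop:monA}
If $f$ is not special, then for every $j$ the subgroup of $G_j$ generated by the mild elements of $\Gamma_j$ has at most $2/\chi$ orbits on $X_j$.
\end{proposition}

\begin{proof}
This subgroup is normal. The quotient $G$ is the Galois group of a cover of the $t_j$-line. By Lemma~\ref{lem:inertia}, the cover is unramified outside $P_0$, and its ramification index above $u\in P_0$ is at most $\rho(u)$. The Riemann--Hurwitz formula gives $-2\le-\chi\cdot\#G$.
\end{proof}

\begin{proposition}\label{prop:monB}
Suppose that $f$ is not postcritically finite, and is either indecomposable or conjugate to a polynomial. Then there is $j\ge1$ such that every $x'\in X_1$ equals $\gamma x$ for some finitary $\gamma\in\Gamma_j$.
\end{proposition}

\begin{proof}
The finitary elements form a normal subgroup of $\Gamma_j$, so its orbits on $X_j$ are blocks. By L\"uroth's theorem there is a decomposition $f^j=R_j\circ S_j$ such that the orbit of $x$ is $\{x':S_j(x')=S_j(x)\}$. By Lemma~\ref{lem:inertia}, $R_j$ has no wandering critical value.

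If $f$ is indecomposable, then $\deg R_1=1$, because $f$ has a wandering critical value. So we may take $j=1$.

If $f$ is a polynomial, we may take $R_j$ and $S_j$ to be polynomials. Every wandering critical point of $f^j$ is critical for $S_j$, and the number of these points tends to infinity. So $\deg S_j\to\infty$. By a theorem of Zieve and M\"uller \cite[Theorem~1.4]{ZM}, every polynomial right factor of an iterate of a non-special polynomial $f$ has the form $S\circ f^i$, with $\deg S$ bounded in terms of $d$. For large $j$ we thus have $S_j=S\circ f^i$ with $i\ge1$, and the orbit of $x$ contains $X_1$.
\end{proof}

\section{Interpolation on the generic fiber}\label{sec:interp}

We now bring together the monodromy and the $v$-adic metric. A \emph{Gauss field} of level $k$ is a nonarchimedean valued extension $\mathcal H$ of $\C_p$, together with an embedding $\Qbar(X_k)\subset\mathcal H$ extending a $v$-embedding, such that $|Q(x)|=\|Q\|$ for all $Q\in\C_p[X]$. Since $f$ has good reduction, the points of $X_k$ and their images under the iterates of $f$ are then integral, with residues transcendental over $\overline{\mathbf F}_p$.

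\begin{lemma}\label{lem:metric}
Let $i\le k$. In a Gauss field of level $k$ we have
\begin{equation}\label{eq:prod}
\prod_{s\in X_k\setminus X_i}|x-s|\le|\varpi|^{k-i}.
\end{equation}
If $\bar f$ is purely inseparable, then also
\begin{equation}\label{eq:diam}
|s-s'|\le|\varpi|^{1/d^i}\qquad\text{for all }s,s'\in X_i.
\end{equation}
\end{lemma}

\begin{proof}
Write $f^k=A/B$, with $A,B\in\OO_F[X]$ having coprime reductions. The polynomial $A-t_kB$ has root set $X_k$ and unit leading coefficient, and $B(x)$ is a unit. Hence $\prod_{s\in X_k\setminus\{x\}}|x-s|=|(f^k)'(x)|$. Dividing by the same identity for $i$ gives \eqref{eq:prod}, since $|f'(t_l)|\le|\varpi|$ for all $l$.

For \eqref{eq:diam} we iterate the congruence used in \cite[\S7]{CD}. The map $\bar f$ is a M\"obius function of $X^d$, and $d$ is a power of $p$. So if $f=A/B$, then $A(s)B(s')-A(s')B(s)$ is congruent modulo $\varpi$ to a unit times $(s-s')^d$. This gives
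\[
|s-s'|^d\le\max\bigl(|f(s)-f(s')|,|\varpi|\bigr)
\]
for any integral $s,s'$ which are not poles of $f$. We apply this $i$ times.
\end{proof}

We will use the following form of the Schwarz lemma. Let $S$ be a finite set of integral elements, and suppose that $|Q(s)|\le\eta$ for all $s\in S$. Then for every integral $z$,
\begin{equation}\label{eq:schwarz}
|Q(z)|\le\max\Bigl(\|Q\|\prod_{s\in S}|z-s|,\ \eta\prod_{s\ne s'\in S}|s-s'|^{-1}\Bigr).
\end{equation}
To see this, divide $Q$ by $\prod_{s\in S}(X-s)$ and apply Lagrange's formula to the remainder.

\begin{definition}
Let $T$ be a finite subset of a nonarchimedean valued field $\mathcal H$. A function $b\colon T\to\mathcal H$ is \emph{$\Lambda$-analytic} if, for every nonempty $S\subset T$ of diameter less than $1$, the Lagrange interpolation polynomial $Q$ of $b|_S$ satisfies $\|Q\|\le\Lambda\min_{s\in S}|b(s)|$.
\end{definition}

If $T$ consists of integral elements, such a function satisfies $|b(s')|\le\Lambda|b(s)|$ whenever $|s-s'|<1$.

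\begin{proposition}\label{prop:rigid}
Let $f$ be as in \textup{(A)} or \textup{(B)}, and let $\Lambda\ge1$ and $\delta>0$. There is $k\ge1$ with the following property. Let $\mathcal H$ be a Gauss field of level $k$, and let $b\colon X_k\to\mathcal H$ be such that $b\circ\gamma$ is $\Lambda$-analytic for every $\gamma\in G_k$. Then
\[
|b(x')-b(x)|\le\delta\,|b(x)|\qquad\text{for all }x'\in X_1.
\]
\end{proposition}

\begin{proof}
\emph{Case} (B). For each $x'\in X_1$, Proposition~\ref{prop:monB} provides a finitary $\gamma\in\Gamma_j$ with $\gamma x=x'$. Choose $i\ge j$ such that these $d$ elements fix every point outside $X_i$, and choose $k>i$ with $\Lambda^2|\varpi|^{k-i}\le\delta$. The set
\[
S:=\{s\in X_k\setminus X_i:|x-s|<1\}
\]
satisfies $\prod_{s\in S}|x-s|\le|\varpi|^{k-i}$ by \eqref{eq:prod}. In particular it contains some point $s_0$. Let $Q$ and $Q_\gamma$ interpolate $b$ and $b\circ\gamma$ on $S\cup\{x\}$. Both have norm at most $\Lambda|b(s_0)|\le\Lambda^2|b(x)|$, and they agree on $S$. Applying \eqref{eq:schwarz} to $Q_\gamma-Q$ at $z=x$ gives the result.

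\emph{Case} (A). By \eqref{eq:diam}, every $X_k$ has diameter less than $1$. If $b(x)=0$ then $b=0$, so we may assume $b(x)=1$. Then for each $\gamma\in G_k$, the polynomial $Q_\gamma$ interpolating $b\circ\gamma$ on $X_k$ has $\|Q_\gamma\|\le\Lambda$.

We choose constants as follows. First take $j\ge1$ with $\Lambda|\varpi|^{j\chi/4}\le\delta$, and put
\[
\eta:=\delta\prod_{s\ne s'\in X_j}|s-s'|.
\]
The product is the Gauss norm of a fixed nonzero element of $K(x)$, so $\eta$ does not depend on $\mathcal H$. Next take finitely many mild elements of $\Gamma_j$ which generate the subgroup $N\subset G_j$ of Proposition~\ref{prop:monA}. Finally take $k>j$ so large that each of these generators $\gamma$ fixes pointwise a set $S_\gamma\subset X_k\setminus X_j$ with $\Lambda|\varpi|^{\wt(S_\gamma)}\le\eta$.

For such a generator, $Q_\gamma-Q_1$ vanishes on $S_\gamma$. So \eqref{eq:diam} and \eqref{eq:schwarz} give
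\[
|b(\gamma z)-b(z)|\le\Lambda|\varpi|^{\wt(S_\gamma)}\le\eta\qquad\text{for all }z\in X_j.
\]
By the ultrametric inequality, $b$ varies by at most $\eta$ on each $N$-orbit in $X_j$. There are at most $2/\chi$ orbits, so one of them, say $S$, has weight at least $j\chi/4$. Fix $s_0\in S$ and apply \eqref{eq:diam} and \eqref{eq:schwarz} to $Q_1-b(s_0)$ and $S$. For every $z\in X_1$ we obtain
\[
|b(z)-b(s_0)|\le\max\bigl(\Lambda|\varpi|^{j\chi/4},\delta\bigr)=\delta.
\]
Taking $z=x$ and $z=x'$ completes the proof.
\end{proof}

\section{Descent for small points}\label{sec:descent}

In this section $V$ is either $\PP^1$ with the height $\hh=\hh_g$, or an abelian variety with a N\'eron--Tate height $\hh$, as in Theorem~\ref{MT}. These heights, and $\hh_f$, are nonnegative and come from ample line bundles with semipositive adelic metrics \cite{Zh}. On a product of such varieties we use the sum of the heights.

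A sequence of points of an irreducible variety $Z/\Qbar$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. Any sequence has a subsequence which is generic in some irreducible subvariety: take a minimal closed set containing infinitely many terms.

We use Yuan's equidistribution theorem \cite[Theorem~3.1]{Yu} in the following form. Let $Z$ be an irreducible subvariety of such a product, defined over a number field $K'$, and fix an embedding of $K'$ in $\C_p$ or $\C$. Then the $\Gal(\Qbar/K')$-orbits of any generic sequence in $Z$ with height tending to $0$ are equidistributed on the (Berkovich or complex) analytic space $Z^{\mathrm{an}}$, with respect to the normalized curvature measure $\mu$. In particular $\mu$ does not depend on the sequence. It gives no mass to proper Zariski closed subsets \cite{CT}. For $(\PP^1,\hh_f)$ at a place of good reduction, $\mu$ is the Dirac mass at the Gauss point.

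\begin{definition}\label{def:indep}
Let $n_\nu\to\infty$ and $\alpha_\nu\in V(\Qbar)$. We say that $(\alpha_\nu)$ is \emph{independent} of $(a_{n_\nu})$ if the following holds for every $m\ge1$. Whenever $\alpha_\nu^1,\dots,\alpha_\nu^m$ are $K$-conjugates of $\alpha_\nu$, and a subsequence of $(a_{n_\nu},\alpha^1_\nu,\dots,\alpha^m_\nu)$ is generic in $Z\subset\PP^1\times V^m$, we have $Z=\PP^1\times W$ for some $W\subset V^m$.
\end{definition}

The next result is the heart of the paper.

\begin{proposition}\label{prop:descent}
Let $(a_n)$ be admissible at $v$. Suppose that $\hh(\alpha_\nu)\to0$ and that $(\alpha_\nu)$ is independent of $(a_{n_\nu})$. Let $\psi$ be a rational function on $V^e$ defined over $K$. For each $\nu$, let $y_\nu$ be an $e$-tuple of $K$-conjugates of $\alpha_\nu$ at which $\psi$ is regular, and suppose that $\beta_\nu:=\psi(y_\nu)$ is a nonzero element of $E_{n_\nu}$. Then for all large $\nu$,
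\[
[E_{n_\nu}:E_{n_\nu-1}]=d\qquad\text{and}\qquad\beta_\nu\in E_{n_\nu-1}.
\]
\end{proposition}

\begin{proof}
The hypotheses pass to subsequences, so it suffices to prove the conclusion along some subsequence. We drop the index $\nu$ where possible. The heights $h(\beta)$ are bounded by a constant $h_0$. Choose $\delta<1/2$ with
\begin{equation}\label{eq:delta}
\log\frac1{2\delta}>[K:\Q]\,(2h_0+\log2).
\end{equation}
Let $\Lambda$ be given by Proposition~\ref{prop:local}, and then let $k$ be given by Proposition~\ref{prop:rigid}.

\emph{Step 1: the conjugates of $\beta$.} For large $\nu$, the equation $f^k(X)=a_{n-k}$ has $N:=d^k$ distinct roots $x_1=a_n,x_2,\dots,x_N$. Passing to a subsequence, we may assume that the set $I$ of indices $i$ for which $x_i$ is conjugate to $a_n$ over $E_{n-k}$ does not depend on $\nu$. For $i\in I$ choose $\sigma_i\in\Gal(\Qbar/E_{n-k})$ with $\sigma_ia_n=x_i$, taking $\sigma_1=1$. Put
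\[
b_i:=\sigma_i\beta=\psi(\sigma_iy)\quad(i\in I),\qquad b_i:=0\quad(i\notin I).
\]

We claim that for every $v$-embedding $\iota$, the function $\iota x_i\mapsto\iota b_i$ is $\Lambda$-analytic. Let $S$ be a subset of diameter less than $1$. If it has no index in $I$, the function vanishes on $S$. Otherwise let $\iota x_i\in S$ with $i\in I$. This point is a node, and $\iota(E)\subset F^{\mathrm{ur}}$. So Proposition~\ref{prop:local}(\ref{loc2}) gives $Q\in\Fb[X]$ with $\iota b_i=Q(\iota x_i)$ and $\|Q\|\le\Lambda|\iota b_i|$.

By Proposition~\ref{prop:local}(\ref{loc1}), any other point $\iota x_l\in S$ is the image of $\iota x_i$ under an element of $\Gal(\overline F/F^{\mathrm{ur}})$. This element fixes $\iota(E)$, and it fixes $\iota a_{n-k}=f^k(\iota x_i)=f^k(\iota x_l)$. Hence $l\in I$ and $\iota b_l=Q(\iota x_l)$. The interpolation polynomial on $S$ is therefore the remainder of $Q$ modulo $\prod_{s\in S}(X-s)$, and so has norm at most $\Lambda|\iota b_i|$. Since every index of $S$ lies in $I$, the same bound holds for each of them. This proves the claim.

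\emph{Step 2: a variety with symmetries.} Consider the points
\[
z_\nu:=\bigl(x_1,\dots,x_N,(\sigma_iy)_{i\in I}\bigr)\in(\PP^1)^N\times(V^e)^I,
\]
where the first $N$ factors carry the height $\hh_f$. Their heights tend to $0$. Passing to a subsequence, we may assume that they are generic in an irreducible variety $Z$, defined over a finite extension $K'/K$. Let $Y\subset(\PP^1)^N$ and $W\subset(V^e)^I$ be its projections.

We now regard the $x_i$ as rational functions on $Y$, and the $b_i$ as rational functions on $W$. The function $x_1$ is nonconstant, and the $x_i$ are the $N$ distinct roots of $f^k(X)=f^k(x_1)$. So $Y$ is a curve, and we may identify $\{x_1,\dots,x_N\}$ with $X_k$ in such a way that $x_1=x$. The group $G_k$ acts on $Y$ by permuting the coordinates.

By independence $\dim Z\ge1+\dim W$, and hence $Z=Y\times W$. Thus $G_k$ acts on $Z$, \emph{permuting the $x_i$ and fixing the $b_i$}. This action is defined over $K'$ and preserves heights.

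\emph{Step 3: equidistribution.} Fix a $v$-embedding, and let $\mu$ be the resulting measure on $Z^{\mathrm{an}}$. For $\gamma\in G_k$, the sequence $(\gamma z_\nu)$ is again generic with height tending to $0$. So $\mu$ is $G_k$-invariant.

Let $U\subset Z$ be a $G_k$-stable dense open subset, defined over $K'$, on which the $x_i$ are finite and distinct and the $b_i$ with $i\in I$ are regular and nonzero. Then $\mu(U^{\mathrm{an}})=1$. For $\xi\in U^{\mathrm{an}}$, let $b_\xi$ be the function $x_i(\xi)\mapsto b_i(\xi)$, with values in the completed residue field $\mathcal H(\xi)$.

The set of $\xi$ for which $b_\xi$ is not $\Lambda$-analytic is open, since it is a finite union of sets defined by strict inequalities between absolute values of regular functions. By Step 1 it contains no conjugate of any $z_\nu$, so it has measure zero. By invariance, the same holds for its translates under $G_k$. Moreover $x_1$ maps $\mu$ to the Dirac mass at the Gauss point, by equidistribution of the $a_{n_\nu}$.

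For $\mu$-almost every $\xi$, therefore, $\mathcal H(\xi)$ is a Gauss field of level $k$, and $b_\xi\circ\gamma$ is $\Lambda$-analytic for all $\gamma\in G_k$. Let $J$ be the set of the $d$ indices $i$ with $x_i\in X_1$. By Proposition~\ref{prop:rigid},
\[
|b_i/b_1-1|\le\delta\qquad\text{$\mu$-almost everywhere, for each }i\in J.
\]
In particular $b_i\ne0$, and so $J\subset I$. The $\sigma_i$ with $i\in J$ fix $a_{n-1}$. Hence $[E_n:E_{n-1}]=d$, and these $\sigma_i$ induce all the $E_{n-1}$-embeddings of $E_n$.

\emph{Step 4: the product formula.} Fix $i\in J$ and put $\vartheta_\nu:=\sigma_i\beta_\nu/\beta_\nu-1$. The open set $|b_i/b_1-1|<2\delta$ has full measure, and this holds for each of the finitely many $K$-embeddings $K'\to\C_p$. So the proportion of the $K$-conjugates of $\vartheta_\nu$ in $\C_p$ having absolute value less than $2\delta$ tends to $1$. If $\vartheta_\nu\ne0$, then
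\[
2h_0+\log2\ge h(\vartheta_\nu)=h(1/\vartheta_\nu)\ge\frac{1-o(1)}{[K:\Q]}\log\frac1{2\delta}.
\]
By \eqref{eq:delta}, $\vartheta_\nu=0$ for large $\nu$. Thus $\beta_\nu\in E_{n_\nu-1}$.
\end{proof}

For $\alpha\in V(\Qbar)$, define the \emph{level} $n(\alpha)$ to be the least $n\ge 0$ such that the set of conjugates of $\alpha$ over $E_\infty$ is stable under $\Gal(\Qbar/E_n)$. Then
\begin{equation}\label{eq:level}
[E(\alpha):E]\le d^{\,n(\alpha)}\,[E_\infty(\alpha):E_\infty].
\end{equation}

\begin{corollary}\label{cor:descent}
Let $\alpha_\nu\in V(\Qbar)$ have bounded degree over $E_\infty$, with $\hh(\alpha_\nu)\to0$ and $n_\nu:=n(\alpha_\nu)\to\infty$. Then $(\alpha_\nu)$ is not independent of $(a_{n_\nu})$.
\end{corollary}

\begin{proof}
We may assume that each $\alpha_\nu$ has exactly $e$ conjugates over $E_\infty$. They define a point of $\Sym^eV$ which is rational over $E_{n_\nu}$ but not over $E_{n_\nu-1}$. Cover $\Sym^eV$ by finitely many affine open sets defined over $K$. Along a subsequence, one fixed coordinate function on one of these sets takes its value in $E_{n_\nu}\setminus E_{n_\nu-1}$. Independence would contradict Proposition~\ref{prop:descent}.
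\end{proof}

\begin{corollary}\label{cor:degree}
The ratio $[K_n:K]/d^n$ is bounded below by a positive constant.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:descent} with $E=K$, $n_\nu=\nu$, $g=X^2$, $\alpha_\nu=1$ and $\psi=1$.
\end{proof}

\section{Small points and preperiodic curves}\label{sec:proofs}

It remains to determine when independence fails. For $\PP^1$ we use the following results of Ghioca, Nguyen and Ye.

\begin{theorem}[{\cite[Theorem~1.1]{GNY1}, \cite[Theorem~2.2]{GNY2}}]\label{thm:GNY}
Let $f_1,\dots,f_m\in\Qbar(X)$ have degree at least $2$, where $m\ge2$ and $f_1$ is not special. Let $H\subset(\PP^1)^m$ be an irreducible hypersurface over $\Qbar$ which dominates every product of $m-1$ of the factors. Suppose that $H$ contains a Zariski dense sequence along which $\sum_i\hh_{f_i}$ tends to $0$. Then $m=2$, and $H$ is preperiodic under $(f_1^a,f_2^b)$ for some $a,b\ge1$ with $\deg f_1^a=\deg f_2^b$.
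\end{theorem}

Note that $f$ is not special in case (B) either, since special maps are postcritically finite.

\begin{lemma}\label{lem:indep}
Let $n_\nu\to\infty$ and $\hh(\alpha_\nu)\to0$. Suppose either that $V$ is an abelian variety, or that $V=\PP^1$ and $(a_{n_\nu},\alpha_\nu)$ is generic in $\PP^1\times\PP^1$. In the second case suppose also that $(a_{n_\nu},\alpha'_\nu)$ is generic for every choice of $K$-conjugates $\alpha_\nu'$ of $\alpha_\nu$. Then $(\alpha_\nu)$ is independent of $(a_{n_\nu})$.
\end{lemma}

\begin{proof}
Let $Z\subset\PP^1\times V^m$ be as in Definition~\ref{def:indep}. Let $x$ be its first coordinate, which is nonconstant, and let $W$ be its image in $V^m$. Suppose that $Z\ne\PP^1\times W$, so that $Z\to W$ is generically finite.

Let $V=\PP^1$. Choose a minimal set $y_1,\dots,y_l$ of the other coordinates over which $x$ is algebraic. Our hypothesis gives $l\ge2$. By minimality, the image of $Z$ under $(x,y_1,\dots,y_l)$ is a hypersurface which dominates every product of $l$ of the factors. This contradicts Theorem~\ref{thm:GNY}.

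Let $V$ be an abelian variety, and fix a complex embedding. Let $\mu_f$ be the measure of maximal entropy of $f$, let $T:=x^*\mu_f$ be the associated curvature current on $Z$, and let $\omega$ be the pullback of the smooth curvature form of $V^m$. For each integer $t\ge1$, we apply equidistribution to the height $\hh_f+t\hh$. The limit measure $\mu$ is proportional to $(T+t\omega)^{\dim Z}$, and does not depend on $t$. Since $Z\to W$ is generically finite, $\omega^{\dim Z}$ has positive mass. Letting $t\to\infty$, we see that $\mu$ is proportional to $\omega^{\dim Z}$. So $\mu_f=x_*\mu$ is absolutely continuous with respect to Lebesgue measure. By Zdunik's theorem \cite{Zd}, $f$ is then a Latt\`es map, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{MT}$]
By \eqref{eq:level}, points of bounded level and of degree at most $e$ over $E_\infty$ have bounded degree over $E$. So part (\ref{MT2}) follows from Corollary~\ref{cor:descent} and Lemma~\ref{lem:indep}.

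For part (\ref{MT1}), let $\Sigma_m$ be the set of pairs $(a_{n(\alpha)},\alpha)$ with
\[
[E_\infty(\alpha):E_\infty]\le e,\qquad\hh_g(\alpha)<1/m,\qquad n(\alpha)>m.
\]
The Zariski closures of the $\Sigma_m$ decrease, so for large $m$ they are all equal to one closed set $Z_*\subset\PP^1\times\PP^1$.

We claim that $Z_*\ne\PP^1\times\PP^1$. Otherwise, as there are only countably many curves over $\Qbar$, we can choose a generic sequence $(a_{n_\nu},\alpha_\nu)\in\Sigma_\nu$. We apply the proof of Corollary~\ref{cor:descent} to it. That proof uses independence only once, in Step 2 of the proof of Proposition~\ref{prop:descent}, and only for the conjugates $\sigma_i\alpha'_\nu$, where $i\in I$ and $\alpha'_\nu$ is conjugate to $\alpha_\nu$ over $E_\infty$.

For these conjugates, the pair $(x_i,\sigma_i\alpha'_\nu)=\sigma_i(a_{n_\nu},\alpha'_\nu)$ is $K$-conjugate to $(a_{n_\nu},\alpha_\nu)$. It is therefore generic, since a curve over $\Qbar$ has only finitely many conjugates. As $f^k(x_i)=f^k(a_{n_\nu})$ with $k$ fixed, the pair $(a_{n_\nu},\sigma_i\alpha'_\nu)$ is generic too. Now the proof of Lemma~\ref{lem:indep}, for a given tuple of conjugates, uses genericity only for the members of that tuple. So it supplies exactly the independence needed in Step 2, and we reach the contradiction of Corollary~\ref{cor:descent}. This proves the claim.

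Each irreducible component of $Z_*$ meets every $\Sigma_m$ in a dense subset. Since the $a_n$ are distinct, no component is a point or a vertical line. Since $\alpha$ determines $n(\alpha)$, no component is a horizontal line. So each component is a curve which dominates both factors and contains a dense sequence of points with height tending to $0$. By Theorem~\ref{thm:GNY} it is preperiodic in the required sense. We take $\mathcal C$ to be the set of these components, and put $\varepsilon:=1/m$ and $D:=e\,d^m$ for a large $m$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{MC}$]
Take $E=K$. By Northcott's theorem, only finitely many points of bounded height have degree at most $D$ over $K$. This gives (\ref{MC2}).

For (\ref{MC1}), take $g=X^2$. We must show that $\mathcal C$ is empty. Suppose that $C\in\mathcal C$, and let $H\subset(\PP^1)^3$ be the closure of
\[
\{(x,y_1,y_2)\in\PP^1\times\mathbf G_m^2:(x,y_1y_2)\in C\}.
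\]
This is an irreducible hypersurface which dominates every product of two factors. Taking $(x,y_1y_2)$ to be a small point of $C$ and $y_2$ to be a root of unity, we obtain a dense sequence of small points for $(f,g,g)$. This contradicts Theorem~\ref{thm:GNY}.

For (\ref{MC3}) and (\ref{MC4}), let $C\in\mathcal C$. Its orbit under $(f^a,g^b)$ consists of finitely many curves, each dominating both factors. So there is $\kappa\ge1$ such that $\hh_f(x)\le\kappa\hh_g(y)+O(1)$ and $\hh_g(y)\le\kappa\hh_f(x)+O(1)$ on all of them. We apply this to the iterates of a point $(a_n,\alpha)\in C$, divide by the common degree of the two iterated maps, and pass to the limit. This gives
\[
\kappa^{-1}d^{-n}\,\hh_f(a_0)\le\hh_g(\alpha)\le\kappa\, d^{-n}\,\hh_f(a_0).
\]
Thus $\alpha$ is preperiodic if and only if $a_0$ is, which proves (\ref{MC4}). Moreover $a_n$ has bounded degree over $K(\alpha)$, so $[K(\alpha):K]/d^n$ is bounded below by Corollary~\ref{cor:degree}. This proves (\ref{MC3}) for the points arising from $\mathcal C$. All but finitely many of the other points have height at least $\varepsilon$.
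\end{proof}

\begin{remark}
Other choices of $E$ give larger fields with a height gap. For example, let $E$ be generated over $K$ by the roots of unity of order prime to $p$. Nonzero Weil heights of points of bounded degree over $E$ are bounded below \cite{AZ}, and we have just seen that $\mathcal C$ is empty for $g=X^2$. So $E_\infty$ has the Bogomolov property.
\end{remark}

\begin{remark}
Special maps must be excluded: Corollary~\ref{MC}(\ref{MC1}) fails for power and Chebyshev maps, and Corollary~\ref{MC}(\ref{MC2}) fails for Latt\`es maps. We have not treated maps with no place of inseparable good reduction, nor the Galois extension generated by \emph{all} the iterated preimages of $a_0$. In both cases one would need a substitute for Proposition~\ref{prop:local}. Our constants are not effective.
\end{remark}

\end{document}
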